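\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\simq}{\sim_{\mathbb Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\bdeg}{bdeg}
\DeclareMathOperator{\bpar}{bpar}

\title{The order of birational unboundedness of $\Q$-Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
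In every dimension $n\ge3$ we find the exact order of growth, as $\eps\to0$, of the degree and of the number of parameters needed to represent all $\eps$-lc Fano varieties up to birational equivalence. Both orders are attained by $\Q$-Fano varieties with Picard number one.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\C$ unless another field is named.

\begin{definition}
A \emph{Fano variety} is a projective klt variety $X$ with $-K_X$ ample. It is \emph{$\Q$-Fano} if it is also $\Q$-factorial. It is \emph{$\eps$-lc} if every prime divisor over $X$ has log discrepancy at least $\eps$.
\end{definition}

Our terminology for singularities follows \cite{Kol}. J.~Lin \cite{Lin} proved that $\Q$-Fano threefolds with Picard number one are birationally unbounded. The following two numbers measure this phenomenon.

\begin{definition}
Let $\mathcal B$ be a class of $n$-dimensional varieties.
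\begin{enumerate}
\item $\bdeg\mathcal B$ is the least $D$ such that every member of $\mathcal B$ is birational to a hypersurface of degree at most $D$ in $\PP^{n+1}$.
\item $\bpar\mathcal B$ is the least dimension of a scheme $T$ of finite type carrying a projective family such that every member of $\mathcal B$ is birational to a closed fibre.
\end{enumerate}
\end{definition}

Each number is finite exactly when $\mathcal B$ is birationally bounded. Our main theorem is the following.

\begin{theorem}\label{main}
Let $n\ge3$ and put
\[
a_n=\max\{2^{n-2},\ 5\cdot2^{n-4}-1\},\qquad
b_n=\max\{2^{n-1}-1,\ 5\cdot2^{n-3}-n-1\}.
\]
Let $\mathcal B_\eps$ be either the class of all $\eps$-lc Fano $n$-folds, or the class of $\eps$-lc $\Q$-Fano $n$-folds with Picard number one. There are constants $c,C>0$, depending only on $n$, such that for all sufficiently small $\eps>0$
\[
c\,\eps^{-a_n}\le\bdeg\mathcal B_\eps\le C\eps^{-a_n},\qquad
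c\,\eps^{-b_n}\le\bpar\mathcal B_\eps\le C\eps^{-b_n}.
\]
\end{theorem}

The constants are not made explicit. The first exponents are
\[
\begin{array}{c|ccccc}
n&3&4&5&6&7\\ \hline
a_n&2&4&9&19&39\\
b_n&3&7&15&33&72
\end{array}
\]

T.~Okada extended Lin's theorem to $n\ge6$ in \cite{Ok1} and to all $n\ge3$ in \cite{Ok2}. These results amount to the statement $\bdeg\mathcal B_\eps\to\infty$. C.~Birkar's proof of the Borisov--Alexeev--Borisov conjecture \cite{B1,B2} shows that both numbers are finite for each $\eps$. Lin's threefolds do not reach the true order. They are birational to hypersurfaces of degree $2k+1$ in $\PP(1,1,1,k,k)$ and have a log discrepancy of order $1/k$, so they need only degree $O(\eps^{-1})$ and $O(\eps^{-2})$ parameters.

The closest quantitative results concern the anticanonical volume. Its largest order is $\eps^{-(2^n-n-1)}$, by C.~Jiang and Y.~Zou \cite{JZ} for $n=3$ and by P.~Bie, P.~Du and Z.~Yu \cite{BDY} in general. The extremal examples there, due to F.~Ambro \cite{A2}, are toric, so they contribute nothing to birational unboundedness. A proof of Theorem \ref{main} has to take account of rationality, and this is why different exponents appear.

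For the lower bounds we construct two series of weighted hypersurfaces which are birational to conic bundles. As in \cite{Lin}, we distinguish them by Sarkisov's method \cite{Sar}. The recursion for the weights is modelled on \cite{A2}. For the upper bounds we decompose a Fano variety into a tower of Mori fibre spaces with bounded fibres, and we estimate the twisting of each step by log canonical thresholds; compare \cite{Jiang,BDY}. The thresholds are bounded by Diophantine approximation of valuations, an idea from toric geometry which is combined with complements in \cite{B2}. The use of contact orders of roots in Section 4 is close to Jiao's projection method \cite{Jiao}, as developed in \cite{BDY}. Finally we show that the estimates for the first two dimensions of the tower improve, unless a projective space splits off birationally.

We write $P\lesssim Q$ if $P\le CQ$ with $C$ depending only on $n$, and $P\asymp Q$ if also $Q\lesssim P$. A quantity is \emph{bounded} if it is $\lesssim1$. Divisors are pulled back to higher models without change of notation.

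\section{Some rigid conic bundles in weighted projective spaces}

We begin with a form of Sarkisov's inequality \cite{Sar}.

\begin{lemma}\label{sark}
Let $\pi\colon W\to S$ be a morphism of smooth projective varieties whose generic fibre is a conic. Suppose that its Brauer class ramifies along a smooth prime divisor $\Delta$. Let $H$ be a base point free divisor of degree $2\mu>0$ on the generic fibre. Then $K_W+H/\mu-\pi^*(K_S+\Delta/4)$ is pseudo-effective.
\end{lemma}

\begin{proof}
Choose a general $\Theta\simq H/\mu$ with small coefficients, so that $(W,\Theta)$ is terminal. By \cite{BCHM} this pair has a minimal model $W_1$ over $S$, and its ample model $S_1$ is birational to $S$. Since $H$ is mobile, $W_1$ is terminal. The $K_{W_1}$-MMP over $S_1$ is crepant for the pair. It ends with a terminal Mori fibre space $\pi'\colon W'\to S'$, where $S'\to S$ is birational. If $H'$ is the transform of $H$, then $K_{W'}+H'/\mu\simq\pi'^*G$ for some $G$, and $K_W+H/\mu-\pi'^*G$ is $\Q$-effective on a common resolution.

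As $W'$ is smooth in codimension two, $\pi'$ is a flat conic bundle of smooth varieties outside a subset of codimension two in $S'$. There we have the standard formula $\pi'_*(K_{W'}^2)\simq-(4K_{S'}+\Delta')$, and the discriminant $\Delta'$ contains the transform of $\Delta$. Intersecting the transforms of two general members of $|H|$, we find that
\[
\mu^{-2}\pi'_*(H'^2)\simq4G-4K_{S'}-\Delta'
\]
is $\Q$-effective. Finally $K_{S'}+\Delta'/4$ is at least the pullback of $K_S+\Delta/4$, because $(S,\Delta/4)$ is canonical.
\end{proof}

Give the variables $x_1,\dots,x_{n-1}$ integer weights $1=w_1\le\dots\le w_{n-1}$. Let $d=aw_{n-1}$, and let $U$ be the space of polynomials of weighted degree at most $d$. Fix a quadratic form $Q(y,z)$ over $\C[x_1,\dots,x_{n-2}]$ whose discriminant $g$ is not a square. For $f\in U$ put $V_f=\{Q(y,z)=f\}\subset\mathbb A^{n+1}$.

\begin{proposition}\label{lower}
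There is an integer $a_0=a_0(n)\ge2$ such that, if $a\ge a_0$ and $\mathcal B$ contains a birational model of $V_f$ for general $f\in U$, then
\[
\bdeg\mathcal B\gtrsim d,\qquad \bpar\mathcal B\gtrsim\prod_{i=1}^{n-1}d/w_i.
\]
\end{proposition}

\begin{proof}
Let $S$ be a smooth projective toric compactification of the torus on which $U$ and $x_1$ define morphisms, and let $\Phi$ be a fibre of $x_1$. For general $f$, the closure $\Delta_f$ of $\{f=0\}$ is smooth and irreducible. Bertini's theorem on the double cover defined by $\sqrt g$ shows that $g$ is not a square on $\Delta_f$. The conic $V_f/\C(S)$ has Brauer class $(g,pf)$, where $p$ is the coefficient of $y^2$ in $Q$. So this class ramifies along $\Delta_f$.

Put $m_i=\lfloor d/((n-1)w_i)\rfloor$; we may assume $m_i\ge16$. The Newton polytope of $f$ contains $\prod[0,m_i]$. Hence every lattice point of $\prod[j,m_i-j]$ gives a section of $jK_S+\Delta_f$. In particular $4K_S+\Delta_f-(m_1-8)\Phi$ is linearly equivalent to an effective divisor.

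Suppose that $V_f$ is birational to a hypersurface of degree $D$, with hyperplane class $H$. Take a resolution $W$ of this hypersurface which maps to $S$. Let $\Gamma\subset W$ be the intersection of $n-1$ general hyperplane sections, and put $e=\Phi\cdot\Gamma\ge1$. Since $1/\mu\le2\le n-1$, Lemma \ref{sark} gives
\[
2g(\Gamma)-2=(K_W+(n-1)H)\cdot\Gamma\ge(m_1-8)e/4.
\]
The field $\C(\Gamma)$ is generated by $x_1$ and a general linear projection. The Castelnuovo--Severi inequality gives $g(\Gamma)\le(D-1)(e-1)$. Thus $D\ge(m_1-8)/8\gtrsim d$.

Next suppose that $V_f$ and $V_{f'}$ are birational, with $f,f'$ general. Take a common resolution $W$, with projections $\pi,\pi'$ to $S$, and let $H$ be the pullback by $\pi'$ of a very ample divisor. For every $\mu>0$ the divisor $K_W+H/\mu$ has degree $-2$ on the general fibre of $\pi'$, so it is not pseudo-effective. By Lemma \ref{sark}, $H$ has degree zero on the fibres of $\pi$. We obtain a birational map $\psi\colon S\dashrightarrow S$ which identifies the two Brauer classes.

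The divisor $\Delta_f$ has positive geometric genus. Every other divisor over $S$ at which $(g,pf)$ ramifies is ruled: it is exceptional over $S$, or toric, or a component of the cylinder $\{gp=0\}$. Hence $\psi$ takes $\Delta_f$ to $\Delta_{f'}$. As both pairs are canonical, $\psi$ identifies $H^0(K_S+\Delta_f)$ with $H^0(K_S+\Delta_{f'})$. Put $k=m_{n-1}-2$. Each $x_i^k$ is a ratio of two sections of $K_S+\Delta_{f'}$, so $(\psi^*x_i)^k$ is a ratio of two elements of $U$. Therefore the numerator and denominator of $\psi^*x_i$ have degree at most $d/(kw_j)$ in $x_j$. Writing $P=\prod d/w_j$, we see that $\psi$ is described by at most $2(n-1)(2/k)^{n-1}P$ coefficients.

Now let a family over $T$ contain a birational model of the general $V_f$. Choose a countable field $k_0\subset\C$ over which all the data are defined. Take $f$ generic over $k_0$, and a point $t\in T$ whose fibre is birational to $V_f$. Let $f'$ be a conjugate of $f$ under $\operatorname{Aut}(\C/k_0(t))$ which is algebraically independent of $f$ over $k_0(t)$. Then $V_{f'}$ is birational to $V_f$, and $f'$ is determined up to a scalar by $f$ and $\psi$. Hence
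\[
\dim U-\dim T\le\operatorname{trdeg}k_0(f,f')/k_0(f)\le1+2(n-1)(2/k)^{n-1}P.
\]
Since $\dim U\ge(n-1)^{1-n}P$, we get $\dim T\gtrsim P$ once $a_0$ is large.
\end{proof}

We now choose the weights. For an integer $M\ge2$ define lists $W(M,j)$ as follows. Put $W(M,0)=(1,1)$. The list $W(M,j)$ is $W(M^2,j-1)$ followed by $MR+1$, where $R$ is the sum of $W(M^2,j-1)$. Apart from the first entry $1$, the entries of $W(M,j)$ have orders $M^{2^j-2^i}$, $0\le i\le j$.

\begin{lemma}\label{chain}
Let $(w_0,w_1,\dots)=W(M,j)$. If $e_i\ge0$, $e_i\equiv e_0w_i\pmod\Z$ and $\sum e_i<1/(2M)$, then $e_i=e_0w_i$ for all $i$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $j>0$ let $e$ be the last of the $e_i$, and $\bar e$ the sum of the others. The numbers $e$ and $M\bar e+e_0$ are congruent and lie in $[0,1)$, so they are equal. Hence $\bar e<1/(2M^2)$, and induction applies.
\end{proof}

Let $m\ge a_0$ be an even integer. We define two hypersurfaces $X=\{Q(y,z)=f\}$ of degree $d$ in weighted projective spaces $\PP$ of dimension $n+1$. In both, $s_0,s_1$ are the variables of weight one, and $f$ is a general form of degree $d$ in the variables other than $y,z$.

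\smallskip
\emph{Series I, $n\ge3$.} The variables of $f$ have weights $W(m,n-2)$. Call the last one $x$; its weight $w_x$ is odd. Put
\[
a=m+1,\quad d=aw_x,\quad w_y=w_z=(d-1)/2,\quad Q=s_0Q_0(y,z)+s_1Q_1(y,z),
\]
where $Q_0,Q_1$ are general quadratic forms over $\C$.

\smallskip
\emph{Series II, $n\ge4$.} The variables of $f$ are $n-2$ variables of weights $W(m^5,n-4)$, with sum $R$, together with $t$ and $x$. Put $a=a_0$ and
\[
w_t=m^3R,\quad w_x=mw_t+m^2R,\quad d=aw_x,\quad w_y+w_z=d-w_t,\quad w_y-w_z=mR.
\]
Let $Q=p(s_0,s_1)y^2+c\,tyz+q(s_0,s_1)z^2$, where $c\in\C$ is general and $p,q$ are general forms of degrees $w_t-mR$ and $w_t+mR$.

\begin{lemma}\label{examples}
In both series $X$ is a $\Q$-Fano $n$-fold with Picard number one. It is $1/(4m)$-lc in Series I and $1/(2a_0m)$-lc in Series II.
\end{lemma}

\begin{proof}
The hypersurface $X$ is a general member of a linear system spanned by monomials, among them $s_0^d,s_1^d,x^a$. So the singular locus of its affine cone lies in $\{s_0=s_1=x=0\}$. On this subspace the derivatives by $s_0,s_1$ in Series I, or by $y,z,t$ in Series II, cut out a set of codimension at least two. The cone is therefore a hypersurface which is regular in codimension three. It is factorial by \cite[XI, 3.14]{SGA}. Thus $X$ is normal and $\Q$-factorial with Picard number one. As $\PP$ is smooth outside $\{s_0=s_1=0\}$, which has codimension two in $X$, we have $K_X=(K_\PP+X)|_X$. The sum of the weights exceeds $d$, so $-K_X$ is ample.

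A toric divisor over $\PP$ is given by a nonzero vector $e$ with $e_i\ge0$, $\min e_i=0$ and $e_i\equiv e_0w_i\pmod\Z$. Its log discrepancy for $(\PP,X)$ is
\[
A=\sum e_i-\min_\nu\langle e,\nu\rangle,
\]
where $\nu$ runs over the exponents of the monomials. On a toric resolution which makes the moving part of the system free, the transform of $X$ is smooth and transverse to the boundary. By adjunction it is enough to bound $A$ from below. Let $\bar e$ be the sum of the $e_i$ belonging to the list $W$.

In Series I we have $A\ge\bar e-\min(e_0,e_1)\ge\bar e/2$. Suppose $A<1/(4m)$. Then Lemma \ref{chain} applies. If $e_0=0$, then $A=e_y+e_z\ge1$. If $e_0>0$, then $e_y$ or $e_z$ vanishes, so $e_0w_y\in\Z$ and $\bar e\ge w_x/w_y>2/(m+1)$. Both cases are impossible.

In Series II the monomials $tyz$ and $x^a$ give
\[
A\ge\bar e+e_x+\max(0,e_t+e_y+e_z-ae_x).
\]
Suppose $A<1/(2am)$. We obtain, in this order,
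\[
e_t+e_y+e_z=ae_x,\qquad e_y-e_z=m\bar e,\qquad e_x=m(e_t+m\bar e),\qquad e_t=m^3\bar e.
\]
Indeed each equation holds modulo $\Z$, and its two sides differ by less than one. For the third equation use $e_t+m\bar e\le ae_x<1/(2m)$, and for the fourth use $m^3\bar e\le me_x<1$. It follows that $\bar e\le e_x/m^4<1/(2m^5)$. Lemma \ref{chain} and the four equations now give $e_i=e_0w_i$ for all variables. Since $\min e_i=0$, we get $e=0$, a contradiction.
\end{proof}

\section{Towers of Mori fibre spaces}

A \emph{valuation} will mean a non-negative rational multiple of a divisorial valuation $\ord_E$. This class is preserved by restriction to subfields and by extension to finite extensions. The log discrepancy $A_X(v)$ is extended homogeneously. We use three theorems of Birkar.

\begin{theorem}\label{birkar}
Fix $n$ and $\gamma>0$. All varieties below are projective of dimension at most $n$, over an algebraically closed field of characteristic zero.
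\begin{enumerate}
\item \cite[Theorem 1.7]{B1} There is $N=N(n)\ge2$ with the following property. If $Y$ is of Fano type, $E$ is reduced, $(Y,E)$ is lc and $-(K_Y+E)$ is nef, then $(Y,E+B)$ is lc for some $B$ with $NB\in|-N(K_Y+E)|$.
\item \cite[Theorem 1.1]{B2} The $\gamma$-lc Fano varieties form a bounded family.
\item \cite[Theorem 1.1, in the general form stated after it]{B3} There is $m_0=m_0(n,\gamma)$ with the following property. Let $Y$ be $\gamma$-lc, and let $H$ be nef and big with $H-K_Y$ pseudo-effective. Suppose that $H$ is the sum of a pseudo-effective integral divisor and an effective divisor whose nonzero coefficients are at least one. Then $|\lfloor m_0H\rfloor|$ defines a birational map.
\end{enumerate}
\end{theorem}

For each Fano variety $X$ we put $L=-K_X$ and fix $B$ as in (1), with $E=0$. Then
\begin{equation}\label{split}
A_X(v)=A_B(v)+v(B),\qquad A_B(v)\ge0,\quad v(B)\ge0,\quad A_B(\ord_E)\in\tfrac1N\Z,
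\end{equation}
where $A_B$ is the log discrepancy of $(X,B)$.

\begin{lemma}\label{mfs}
Let $X$ be an $\eps$-lc Fano variety with $0<\dim X\le n$, and let $0<\gamma\le1/N$. There are a Mori fibre space $Y\to S$, with $Y$ of Fano type and birational to $X$, and a rational number $\tau$, such that:
\begin{enumerate}
\item every prime divisor on $Y$ is a divisor on $X$ or has $A_X<\gamma$;
\item the generic fibre $F$ is $\gamma/2$-lc, and the pushforward of $L$ to $F$ is $\Q$-linearly equivalent to $-K_F/\tau$;
\item $1\le\tau\le1+1/\eps$, and $|mL|$ is birational for some $m\le C(n,\gamma)\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \cite{BCHM} throughout. Let $X'\to X$ be a $\Q$-factorial model extracting exactly the divisors with $A_X<\gamma$, and let $E$ be their sum. Then $X'$ is $\gamma$-lc and $K_{X'}+\Delta=-L$, where $E/2\le\Delta\le E$. Let $\tau$ be the least number for which $K_{X'}+\tau L=(\tau-1)L-\Delta$ is pseudo-effective. It is rational and at least one. By \eqref{split}, each component of $E$ has $A_B=0$, so it has coefficient at least $\eps$ in the pullback of $B$. Hence $\tau\le1+1/\eps$.

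For $k=\lceil4\tau\rceil$ the divisor $kL-2E$ is pseudo-effective. Applying Theorem \ref{birkar}(3) to $kL=(\lfloor kL\rfloor-E)+(\{kL\}+E)$ gives (3).

Choose a general $\Theta\simq\tau L$ such that $(X',\Theta)$ is $\gamma/2$-lc. This pair has a good minimal model, and its ample model has smaller dimension. Over the ample model run the MMP of the canonical divisor. It is crepant for the pair and ends with the required $Y\to S$.
\end{proof}

The base $S$ is of Fano type \cite[Lemma 2.8]{PS}. So the ample model of $-K_S$ is a Fano variety, obtained from $S$ by a birational contraction. Starting from an $\eps$-lc Fano $n$-fold $X_0=X$, we get in this way Mori fibre spaces $Y_l\to S_l$ and Fano varieties $X_{l+1}$, until we reach a point. We take $\gamma=1/N$ for $l=0$. For $l\ge1$ we take a constant $\gamma_1=\gamma_1(n)$ which is specified at the end of Section 4; its choice involves only the step $l=0$.

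Write $A_l,L_l,\tau_l$ for the data of $X_l$, and put
\[
k_l=\C(X_l),\qquad r_l=\dim X_l-\dim X_{l+1},\qquad d_l=r_0+\dots+r_{l-1}.
\]
A divisor $D\simq L_l$ on $X_l$ is \emph{effective over} a subfield $k$ if $v(D)\ge0$ for all $v$ trivial on $k$. Let $\alpha_l$ be the largest number in $(0,1]$ such that $A_l(v)\ge\alpha_lv(D)$ whenever $v$ is trivial on $k_{l+1}$ and $D\simq L_l$ is effective over $k_{l+1}$. Finally put
\[
\lambda_0=1/\tau_0,\qquad \lambda_l=(\alpha_0\cdots\alpha_{l-1})^{-1}\quad(l\ge1).
\]

\begin{lemma}\label{cbf}
\begin{enumerate}
\item Every valuation $u$ of $k_{l+1}$ extends to a valuation $v$ of $k_l$ with $A_l(v)\le A_{l+1}(u)$.
\item Let $G$ be a $\Q$-divisor on a resolution of $X_{l+1}$. If $L_l-G$ is $\Q$-effective on a resolution of $X_l$, then $L_{l+1}-\alpha_lG$ is pseudo-effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W\to Z$ be a sufficiently high smooth model of $Y_l\to S_l$. We recall the canonical bundle formula \cite[Theorem 2.7]{A1}. Suppose that $K_W+\Theta\simq G'$ for a divisor $G'$ on $Z$, and that the generic fibre of $(W,\Theta)$ is crepant to a klt pair with effective boundary. Then $G'\simq K_Z+B_Z+M_Z$. Here $M_Z$ is the pushforward of a nef divisor, and is nef if $Z$ is high enough. The coefficient of $B_Z$ at a prime divisor $u$ is $1-\min A_{W,\Theta}(v)$, the minimum being over the extensions $v$ of $\ord_u$.

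Write $K_W+\Delta=-L_l$, and let $j\Gamma\in|jL_l|$ be general, with $j$ large and divisible. Then $v(\Gamma)\le A_l(v)/j$ for all $v$. Take $\Theta=\Delta+\Gamma$ and $G'=0$. The crepant boundary on $Y_l$ is effective, so the pushforward of $B_Z$ to $S_l$, and hence to $X_{l+1}$, is effective. Since $-(K_Z+B_Z)$ is nef, the negativity lemma gives $K_Z+B_Z\ge K_{X_{l+1}}$ on $Z$. Thus $(1-1/j)\min A_l(v)\le A_{l+1}(u)$. Letting $j\to\infty$ proves (1).

For (2), take an effective $D\simq L_l-G$ and a rational $\alpha\in(0,\alpha_l)$. The formula applies to $\Theta=\Delta+\alpha D+(1-\alpha)\Gamma$ and $G'=-\alpha G$. By (1) we again have $K_Z+B_Z\ge K_{X_{l+1}}$. Hence $L_{l+1}-\alpha G$ is pseudo-effective.
\end{proof}

\begin{definition}
Let $k=k_j$ with $j\ge l$. A \emph{coordinate system} of $k_l/k$ is a transcendence basis $z=(z_i)$ with $[k_l:k(z)]\lesssim1$. Let $C_i$ be the curve with function field $k_l$ over the field generated by $k$ and the coordinates other than $z_i$. Write $\deg_ih$ for the degree of $h\in k_l^*$ on $C_i$. We say that $z$ has \emph{widths} $\ell_i$ if $\ell_i\ge1/\tau_l$ and $L_l\cdot C_i\lesssim\ell_i$.
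\end{definition}

On a high model over $k$ the fibres $\Phi_i$ of the $z_i$ are nef, with $\Phi_i^2=0$. Their product is $[k_l:k(z)]$, and omitting $\Phi_i$ from the product gives the class of $C_i$. The implied constants in the definition will be enlarged a bounded number of times.

\begin{lemma}\label{width}
Let $x$ be a transcendence basis of $k_l/k_{l+1}$ consisting of ratios of sections of the system $|mL_l|$ of Lemma \ref{mfs}. Let $z'$ be a coordinate system of $k_{l+1}/k$, with curves $C_i'$. Then $(x,z')$ is a coordinate system of $k_l/k$. The degree of $L_l$ is $\lesssim1/\tau_l$ on the curves belonging to $x$, and $\lesssim\alpha_l^{-1}L_{l+1}\cdot C_i'$ on the curve $C_i$ belonging to $z_i'$.
\end{lemma}

\begin{proof}
Write $L,\tau,r$ for $L_l,\tau_l,r_l$, and let $\widetilde F$ be the generic fibre of a high model over $k_{l+1}$. By Lemma \ref{mfs}(2) and Theorem \ref{birkar}(2),
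\[
L^r\cdot\widetilde F\le\tau^{-r}(-K_F)^r\lesssim\tau^{-r}.
\]
The difference between $mL$ and a fibre of any $x_i$ is effective. This gives the first two assertions.

Let $V$ be the $(r+1)$-fold lying over $C_i'$, and $\Phi$ a fibre of $z_i'$. Suppose that $s>0$ is rational and $(r+1)s\,L^r\cdot\Phi<L^{r+1}$ on $V$. Then $L-s\Phi$ is big on $V$ by Siu's inequality \cite[Theorem 2.2.15]{Laz}. Hence $L-G$ is $\Q$-effective for a divisor $G$ which differs from $s\Phi$ by a pullback from the parameter space of the curves $C_i'$. Lemma \ref{cbf}(2) gives $\alpha_ls\,\Phi\cdot C_i'\le L_{l+1}\cdot C_i'$. Since $L^r\cdot\Phi=(L^r\cdot\widetilde F)(\Phi\cdot C_i')$ on $V$, we conclude that
\[
L\cdot C_i\le m^rL^{r+1}\cdot V\le(r+1)m^r(L^r\cdot\widetilde F)\,\alpha_l^{-1}L_{l+1}\cdot C_i'\lesssim\alpha_l^{-1}L_{l+1}\cdot C_i'.\qedhere
\]
\end{proof}

\section{Approximation of valuations}

For a rational top form $\omega$ and $v=c\ord_E$ put $\|\omega\|_v=c(1+\ord_E\omega)$. This number does not change under finite field extensions. If $z$ is a transcendence basis over a subfield $k$ and $\omega$ is a top form of $k$, define
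\[
\df(v,z/k)=\|\dlog z\wedge\omega\|_v-\|\omega\|_{v|_k},\qquad \dlog z=\bigwedge dz_i/z_i.
\]
This \emph{defect} does not depend on $\omega$ and is additive in towers. It is non-negative, since $\omega$ may be chosen to be a $\dlog$ form with $\|\omega\|=0$, and $\dlog$ forms have at most simple poles. It vanishes if $v|_{k(z)}$ is a \emph{Gauss extension} of $v|_k$, that is, if the value of each polynomial in $z$ is the least value of its terms.

\begin{lemma}\label{roots}
Let $k'/k$ be a finite extension, let $h_1,\dots,h_j\in k'^*$, and let $P$ be a nonzero $k$-multiple of $\Nm(T_0+\sum h_iT_i)$. Suppose that two valuations $v,w$ of $k$ differ by at most $\eta$ on the nonzero coefficients of $P$. Then for each extension $v'$ of $v$ to $k'$ there is an extension $w'$ of $w$ with $|w'(h_i)-v'(h_i)|\le2^{j+1}\eta$ for all $i$.
\end{lemma}

\begin{proof}
Put $h_0=1$, extend $v$ and $w$ to $\bar k$, and let $\sigma$ run over the embeddings of $k'$ in $\bar k$. By Gauss's lemma,
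\[
\varphi_v(t):=\min_\nu\bigl(v(P_\nu)+\langle\nu,t\rangle\bigr)=\text{const}+\sum_\sigma\min_i\bigl(t_i+v(\sigma h_i)\bigr).
\]
The same holds for $w$, and $|\varphi_v-\varphi_w|\le\eta$. Take the difference with step $c>0$ in each of the $j+1$ variables in turn. This operation sends $\min y_i$ to the length of $\bigcap[y_i,y_i+c]$. At the point $t_i=-v'(h_i)$ it gives at least $c$ for $\varphi_v$, hence at least $c-2^{j+1}\eta$ for $\varphi_w$. So for every $c>2^{j+1}\eta$ some $\sigma$ satisfies $|w(\sigma h_i)-v'(h_i)|<c$ for all $i$.
\end{proof}

Until Proposition \ref{dir} we fix $l$ and drop it from $A_l,L_l,\tau_l,r_l$. Let $z$ be a coordinate system of $k_l/k$ with widths $\ell_i$. Call an algebraic function over $k(z)$ \emph{small} if it is a root of a nonzero polynomial of bounded degree whose coefficients lie in $k[z]$ and have degree $\lesssim\tau\ell_i$ in $z_i$. For $h\in k_l^*$ this means $\deg_ih\lesssim\tau\ell_i$. By resultants, smallness is preserved by a bounded number of field operations and by taking roots of polynomials of bounded degree with small coefficients. By implicit differentiation, it is preserved by $\partial/\partial z_i$ and by the derivations of $k$.

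Let $\omega_B$ be an $N$-canonical form with divisor $-NB$, and let $\omega$ be a top form of $k$. Put $g=\omega_B/(\dlog z\wedge\omega)^N$, so that
\begin{equation}\label{AB}
A_B(v)=v(g)/N+\df(v,z/k)+\|\omega\|_{v|_k}.
\end{equation}
\emph{The function $g$ is small.} To see this, take a transcendence basis $y_i=s_i/s_0$ of $k_l/\C$, where the $s_i$ are sections of $mL$. The $y_i$ are small, hence so is the Jacobian $\dlog y/(\dlog z\wedge\omega)$. The polar divisor of $(\dlog y)^N/\omega_B$ on $X_l$ is at most $N\sum\Div s_i$, so this function is small as well.

\begin{lemma}\label{move}
Let $v$ be a valuation of $k_l$, let $D\simq L$ be effective over $k$, and let $p_i\in\Q$. Put
\[
e=\sum\ell_i\bigl(|p_i-v(z_i)|+\df(v,z/k)\bigr).
\]
The Gauss extension $w_0$ of $v|_k$ with $w_0(z_i)=p_i$ has an extension $w$ to $k_l$ such that
\[
A_B(w)-A_B(v)\lesssim\tau e,\qquad|w(B)-v(B)|\lesssim e,\qquad|w(D)-v(D)|\lesssim e.
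\]
\end{lemma}

\begin{proof}
Put $\partial_i=z_i\,\partial/\partial z_i$. Replacing $z_i$ by a function $P$ and using that defects are non-negative gives $v(\partial_iP)\ge v(P)-\df(v,z/k)$. If $P\in k[z]$, Lagrange interpolation expresses each term of $P$ as the result of applying to $P$ a polynomial in the $\partial_i$, with rational coefficients and of degree at most $\sum\deg_{z_i}P$. So $v(P)$ exceeds the least value of a term by at most $\df(v,z/k)\sum\deg_{z_i}P$. Consequently $|v(P)-w_0(P)|\lesssim Je$ whenever $\deg_{z_i}P\lesssim J\ell_i$ for all $i$.

Take $J$ sufficiently divisible. Write $JD=JB+\Div h$, and choose a general function $f\in H^0(X_l,JB)$. As $|JB|$ is free, $v'(f)=-Jv'(B)$ for $v'=v$ and for the finitely many extensions $v'$ of $w_0$. The three functions $g^{J/\tau},f,h$ have $\deg_i\lesssim J\ell_i$. After clearing denominators, the coefficients of their norm form over $k(z)$ satisfy the same degree bounds. Apply Lemma \ref{roots} and \eqref{AB}.
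\end{proof}

\begin{lemma}\label{adapt}
Let $(x,z')$ be a coordinate system of $k_l/k$ as in Lemma \ref{width}, with widths $\ell_i$ equal to $1/\tau$ on $x$. Let $v$ be a valuation of $k_l$, and let $D\simq L$ be effective over $k_{l+1}$. There are a coordinate system $(z,z')$ with the same widths, and a valuation $w$ which agrees with $v$ on $k_{l+1}$, such that
\[
\df(w,z/k_{l+1})=0,\qquad A(w)\lesssim A(v),\qquad|w(D)-v(D)|\lesssim A(v).
\]
\end{lemma}

\begin{proof}
Smallness will refer to $(x,z')$. Put $k'=k(z')$. The field $k_{l+1}$ is finite over $k'$, so defects over these two fields agree. Let $\omega'=\dlog z'\wedge\omega$ and $\omega_j=dx_1\wedge\dots\wedge dx_j\wedge\omega'$.

\emph{Claim.} Let $\mathcal P$ be a bounded set of nonzero small elements of $k'(x_1,\dots,x_j)$. This field has a small transcendence basis $z_1,\dots,z_j$ over $k'$, and a valuation $v^*$ which agrees with $v$ on $k'$ and on $\mathcal P$, such that
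\[
\df(v,(z_1,\dots,z_j)/k')=\|\omega_j\|_v-\|\omega_j\|_{v^*}.
\]

We use induction on $j$, the case $j=0$ being trivial. Put $k''=k'(x_1,\dots,x_{j-1})$. We may assume that $\mathcal P$ consists of polynomials in $x_j$ of bounded degree with small coefficients in $k''$, and that it contains $x_j$ and all nonzero derivatives of its members. Let $c_1,c_2,\dots$ be their distinct roots. Extend $v$, and put $\rho=\max v(x_j-c_i)$. Choose $P\in\mathcal P$ of least degree having a root, say $c_1$, with $v(x_j-c_1)=\rho$. The roots with this property are those in the disc $v(c-c_1)\ge\rho$. If $P$ had two roots in the disc, counted with multiplicity, then $P'$ would have one, by the Newton polygon in residue characteristic zero. Hence $P$ has only one, and $v(P'/P)=-\rho$. With $z_j=P$ we get
\begin{equation}\label{onestep}
\df(v,z_j/k'')=\|\omega_j\|_v-\|\omega_{j-1}\|_v-\rho.
\end{equation}

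Apply the induction hypothesis to the leading coefficients of the members of $\mathcal P$ and to the nonzero coefficients of $\Nm(T_0+\sum_{i>1}(c_i-c_1)T_i)$, the norm being taken from the splitting field to $k''$. By Lemma \ref{roots} with $\eta=0$, the resulting $v^*$ extends to the splitting field with $v^*(c_i-c_1)=v(c_i-c_1)$. Take its Gauss extension with $v^*(x_j-c_1)=\rho$. Then
\[
v^*(x_j-c_i)=\min\{\rho,v(c_i-c_1)\}=v(x_j-c_i),
\]
so $v^*$ agrees with $v$ on $\mathcal P$. Also $\|\omega_j\|_{v^*}-\|\omega_{j-1}\|_{v^*}=\rho$. Together with \eqref{onestep} this proves the claim.

The function $g'=\omega_B/\omega_r^N$ is small. Apply the claim, with $j=r$, to the nonzero coefficients of $\Nm(T_0+g'T_1)$. By Lemma \ref{roots}, $v^*$ extends to $k_l$ with $v^*(g')=v(g')$. Therefore
\[
\df(v,z/k_{l+1})=A_B(v)-A_B(v^*)\le A(v).
\]

Since $z_j$ is a small rational function of $(x,z')$, its fibre is bounded above by a bounded multiple of $\sum\tau\ell_i\Phi_i$, where the $\Phi_i$ are the fibres of the old coordinates. Multiply out these classes, using $\Phi_i^2=0$ and $\tau\ell_i=1$ on $x$. This shows that $(z,z')$ is a coordinate system with widths $\ell_i$. Finally apply Lemma \ref{move} to $z$ over $k_{l+1}$, with $p_i=v(z_i)$. Here $e\lesssim A(v)/\tau$, and we obtain $w$.
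\end{proof}

\begin{proposition}\label{dir}
\begin{enumerate}
\item If $X_l$ is $\delta$-lc, then $\alpha_l\gtrsim\delta^{r_l}$.
\item There is a constant $c>0$ with the following property. Let $0<\kappa\le1$ and $\sigma=\max(\tau_0,1/\kappa)$. If a prime divisor $u$ over $X_j$, $j\ge1$, satisfies
\[
A_j(u)\le c\,\kappa\prod_{l<j}(\sigma\lambda_l)^{-r_l},
\]
then some prime divisor $E$ over $X_0$ lying over $u$ has $A_0(E)<\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following remark twice. If $z$ is a coordinate system and a nontrivial valuation is integer-valued on $k(z)$, then it equals $b\ord_E$ with $b\ge[k_l:k(z)]^{-1}\gtrsim1$.

(1) Let $v$ be trivial on $k=k_{l+1}$, and let $D$ be effective over $k$. Take $z$ and $w$ from Lemma \ref{adapt}, and put $\xi=\max|w(z_i)|$. Lemma \ref{move} with $p=0$ compares $w$ with the trivial valuation. It gives $w(D)\lesssim\xi$, so $v(D)\lesssim A_l(v)+\xi$. It remains to show that $A_l(w)\gtrsim\delta^{r_l}\xi$, and we may rescale so that $\xi=1$.

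Let $c'>0$ be a small constant. One of the $w(z_i)$ is $\pm1$. So Dirichlet's theorem gives an integer $1\le q\lesssim(c'\delta)^{1-r_l}$ and an integer vector $p\ne0$ with $|qw(z_i)-p_i|\le c'\delta$. Apply Lemma \ref{move} to $qw$ and $p$. We get $w'$ with $A_l(w')-qA_l(w)\lesssim c'\delta$, while $A_l(w')\gtrsim\delta$ by the remark. Hence $qA_l(w)\gtrsim\delta$.

(2) Start with $\ord_u$. For $l=j-1,\dots,0$, extend the valuation to $k_l$ by Lemma \ref{cbf}(1), and then apply Lemmas \ref{width} and \ref{adapt}, with $D=B$. We obtain a coordinate system $z$ of $k_0/k_j$, and an extension $v$ of $\ord_u$, with
\[
\df(v,z/k_j)=0,\qquad A_0(v)\lesssim A_j(u).
\]
The $r_l$ coordinates introduced at step $l$ have widths $\ell_i=\lambda_l$.

As $\sigma\ell_i\ge1$, Dirichlet's theorem gives an integer $1\le q\lesssim\prod(\sigma\ell_i/c')$ and integers $p_i$ with $|qv(z_i)-p_i|\le c'/(\sigma\ell_i)$. Choose $c$, in terms of $c'$, so that $qA_0(v)\le c'\kappa$. Apply Lemma \ref{move} to $qv$ and $p$; here $e\lesssim c'/\sigma$. We get an extension $w=b\ord_E$ of $q\ord_u$ with $A_B(w)\lesssim c'$ and $w(B)\lesssim c'\kappa$. By the remark, $b\gtrsim1$. For small $c'$ we have $A_B(E)<1/N$, so $A_B(E)=0$ by \eqref{split}. Then $A_0(E)=w(B)/b<\kappa$.
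\end{proof}

For $j=1$ this proof uses only the first step of the tower. Taking $j=1$ and $\kappa=1$, we may therefore fix $\gamma_1\le1/N$ so that every divisor with $A_1<\gamma_1$ lies under a divisor with $A_0<1$. A divisor on $X_1$ is a divisor on $S_0$, and so lies under a divisor on $Y_0$. By Lemma \ref{mfs}(1),
\begin{equation}\label{lift}
\text{every prime divisor on $Y_1$ lies under a prime divisor with $A_0\le1$.}
\end{equation}
Taking instead $\kappa=\eps$, so that $\sigma\le2/\eps$, we find that $X_j$ is $\delta_j$-lc with
\begin{equation}\label{mld}
\delta_j\gtrsim\eps\prod_{l<j}(\lambda_l/\eps)^{-r_l}.
\end{equation}

\section{Irrational fibres of dimension at most two}

\begin{lemma}\label{surface}
Let $Y$ be a normal projective geometrically integral surface over a field $k$ of characteristic zero. Let $(Y,E+\Theta)$ be a plt pair, with $E$ prime, $\Theta$ big and $K_Y+E+\Theta\simq0$.
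\begin{enumerate}
\item The curve $E$ is smooth and geometrically irreducible.
\item Let $(Y,E+\Sigma)$ be an lc pair with $K_Y+E+\Sigma\simq0$. Suppose that $\Diff_E\Sigma$ has coefficient at least $1/2$ at exactly two points, both $k$-rational. Then $Y$ is $k$-rational.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Theta\simq H+G$ with $H$ ample and $G\ge0$. For small $\eta>0$, the pair $(Y,E+(1-\eta)\Theta+\eta G)$ has non-klt locus $E$ and anti-ample log canonical divisor. By the connectedness theorem $E$ is geometrically connected. It is normal because $(Y,E+\Theta)$ is plt. This proves (1).

In (2) we have $E\cong\PP^1_k$ by adjunction. As $\Theta$ is big, $Y$ is of Fano type. Successively contract extremal rays on which $E$ is positive. The birational steps do not contract $E$, and they are crepant for both pairs, so they preserve the hypotheses. Suppose that we reach a fibration over a curve. Since $\Theta$ is big, $E$ has degree less than two on the fibres. Then $E$ is a section and $Y$ is $k$-rational.

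Otherwise we reach a surface of Picard number one, on which $E^2>0$. Each singular point on $E$ contributes at least $1/2$ to the different, so it is one of the two $k$-points. By the classification of plt surface germs, the preimage of $E$ on the minimal resolution is a chain of smooth rational curves. All its components and nodes are defined over $k$, and it supports a divisor of positive square. After contracting $(-1)$-curves of the chain, some component $C$ has $C^2\ge0$. If $C^2=0$, it has a neighbour in the chain. If $C^2>0$, blow up $k$-points on $C$ until $C^2=0$. In both cases $|C|$ defines a conic bundle over $\PP^1_k$ with a section, so $Y$ is $k$-rational.
\end{proof}

\begin{proposition}\label{gain}
Suppose that $k_0$ is not purely transcendental over any $k_j$ with $1\le d_j\le2$.
\begin{enumerate}
\item If $r_0=1$, then $\alpha_0=1$.
\item If $r_0=2$, then $\alpha_0\gtrsim\eps$.
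\item If $r_0=r_1=1$, then $\alpha_1\gtrsim\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $r_l=1$. Every closed point $u$ of the generic fibre of $Y_l\to S_l$ has $A_l(u)\le1$, and
\[
2/\tau_l=\deg L_l=2-\sum(1-A_l(u))\deg u.
\]
Hence for $D\simq L_l$ effective over $k_{l+1}$,
\begin{equation}\label{conic}
\deg u\ge2\quad\Longrightarrow\quad A_l(u)\ge1/\tau_l\ge\ord_uD.
\end{equation}
In (1) the conic has no rational point, so (1) follows.

In (2) and (3) let $k=k_j$ with $d_j=2$, and write $A,L,\tau$ for $A_0,L_0,\tau_0$. Let $\widetilde F$ be the generic fibre over $k$ of a high resolution of $X_0$, and write $K_{\widetilde F}+\Delta=-L$. Let $D\simq L$ be effective over $k$, and suppose that its threshold $\mu=\min A(v)/v(D)$ on $\widetilde F$ is less than one. Since $L$ is nef and big, tie-breaking applies: after an arbitrarily small perturbation of $D$, exactly one prime divisor $E$ computes $\mu$. For general $\Gamma\simq L$, the sub-pair
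\begin{equation}\label{plt}
(\widetilde F,\ \Delta+\mu D+(1-\mu)\Gamma)
\end{equation}
has $\Q$-trivial log canonical divisor, and $E$ is its only non-klt place. Suppose that a normal projective model $Y$ contains $E$ and that all its other curves have $A\le1$. Then \eqref{plt} induces on $Y$ a pair $(Y,E+\Theta)$ as in Lemma \ref{surface}.

\smallskip
(2) We must show that $\mu\gtrsim\eps$. Let $F$ be the generic fibre of $Y_0\to S_0$. Obtain $Y$ from $F$ by extracting $E$ if necessary. Apply Theorem \ref{birkar}(1) to a $-(K_Y+E)$-minimal model and pull back. This gives an lc pair $(Y,E+\Sigma)$ with $N\Sigma\in|-N(K_Y+E)|$. A general member of this system will do, so we may take $\Sigma$ defined over $k$.

Let $B'$ be the pushforward of $E+\Sigma$ to $F$. By Theorem \ref{birkar}(2), the pairs $(F,B')$ and their minimal log resolutions $F'$ are geometrically bounded. As $E$ is an lc place of $(F,B')$, it is either a curve on $F'$, or the monomial valuation with coprime weights $p,q$ at a node of the reduced boundary. Suppose $p\ne q$. Since $E$ is geometrically irreducible, the node and its two branches are defined over $k$. So $\Diff_E\Sigma$ is the sum of two $k$-points, and Lemma \ref{surface} shows that $F$ is $k$-rational, contrary to assumption.

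Thus $E$ lies on $F'$ or on the blow up of one node. By boundedness, every effective divisor $\Q$-linearly equivalent to $-K_F$ has bounded order along $E$. As $D$ is nef on $\widetilde F$, it is at most the pullback of its pushforward to $F$. Hence $\ord_ED\lesssim1$ and $\mu\gtrsim\eps$.

\smallskip
(3) Let $G$ be the generic fibre of $Y_1\to S_1$, so that $\widetilde F\to G$ is a conic fibration. By \eqref{conic} it suffices to prove $A_1(u)\gtrsim\eps$ for every $k$-point $u$ of $G$. Suppose that $A_1(u)\le c\eps$, with $c$ a small constant. Note that $G\cong\PP^1_k$.

Let $\Phi$ be the fibre over $u$, and put $s=\tau L^2$, computed on $\widetilde F$. We have $L\cdot\Phi=2/\tau$. Also $s\gtrsim1/\tau$, because $|mL|$ is birational. By Siu's inequality $L-s\Phi/5$ is big, so we may choose $D\ge s\Phi/5$. By Lemma \ref{cbf}(1), after tie-breaking we have
\begin{equation}\label{mu}
\mu\le6c\eps/s\lesssim c.
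\end{equation}
Since $\alpha_0=1$, the divisor $E$ is vertical, over a closed point $u'$ of $G$. By \eqref{lift}, we may assume that every other fibre of $\widetilde F\to G$ has a component with $A\le1$. Keep one such component in each of these fibres, keep $E$ over $u'$, and contract all other fibre components. This gives a model $Y$ as above. In particular $E$ is geometrically irreducible, so $u'$ is a $k$-point. Let $bE$ be the fibre of $Y$ over $u'$. We claim that
\begin{equation}\label{order}
\ord_ED\lesssim A(E)+sb.
\end{equation}

Let $z'$ be a coordinate of $G\cong\PP^1_k$ vanishing at $u'$, and take $x$ as in Lemma \ref{width}. On a fibre of $x$ the degree of $L$ is at most $mL^2\lesssim s$. So $(x,z')$ has widths $1/\tau$ and $\max(s,1/\tau)\lesssim s$. Apply Lemma \ref{adapt} to $\ord_E$, obtaining $z$ and $w$. Then $w$ has defect zero for $(z,z')/k$, and $w(z')=b$. Put $\xi=w(z)$. Lemma \ref{move} with $p=(0,0)$ gives
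\[
\ord_ED\lesssim A(E)+|\xi|/\tau+sb.
\]
If $\xi\ne0$, apply Lemma \ref{move} again with $p=(\xi,0)$. We get a valuation $w'=b'\ord_{E'}$, trivial on $k_1$, with $b'\gtrsim|\xi|$ and
\[
A_B(w')\lesssim A(E)+\tau sb,\qquad w'(B)\lesssim A(E)+sb.
\]
If $A_B(E')\ne0$, then $|\xi|\lesssim A_B(w')$ by \eqref{split}. If $A_B(E')=0$, then $w'(B)=A(w')\gtrsim|\xi|/\tau$ by \eqref{conic}. In both cases $|\xi|/\tau\lesssim A(E)+sb$, which proves \eqref{order}.

Since $A(E)=\mu\ord_ED$, the estimates \eqref{mu} and \eqref{order} give $\eps\le A(E)\lesssim c\eps b$ for small $c$. We may therefore assume $b\ge5$.

Let $n_i$ be the indices of the geometric singular points of $Y$ on $E$. They divide $b$, because $bE$ is Cartier. From $E^2=0$ and $K_Y\cdot E=-2/b$, adjunction gives $\sum(1-1/n_i)=2-2/b$. Over $\bar k$ the fibration has a section. It meets $E$ with intersection number $1/b$, so some $n_i$ equals $b$. It follows that there are exactly two singular points on $E$, both of index $b$. On the minimal resolution, the transform of $E$ has square $-(q_1+q_2)/b$, where $q_i$ is prime to $b$ and depends only on the germ of $(Y,E)$ at the $i$-th point. If the points were conjugate, then $q_1=q_2$ and $b$ would divide $2$. So both are $k$-points.

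Finally $\Diff_E\Theta$ has degree two, and its coefficients at these points are at least $1-1/b$. Its other coefficients are at most $2/b<1/2$. Lemma \ref{surface}, with $\Sigma=\Theta$, shows that $k_0$ is purely transcendental over $k_2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

It is enough to prove the lower bounds for the smaller class and the upper bounds for the larger one.

\subsection*{Lower bounds}
Choose an even $m\asymp1/\eps$ for which the varieties of Lemma \ref{examples} are $\eps$-lc. Fix a general $Q$ and set $s_0=1$. We are then in the situation of Proposition \ref{lower}.

In Series I the ratios $d/w_i$ have orders $m^{2^i}$, $0\le i\le n-2$. Thus
\[
d\asymp m^{2^{n-2}},\qquad\prod d/w_i\asymp m^{2^{n-1}-1}.
\]
In Series II they have orders $1$, $m$ and $m^{5\cdot2^i-1}$, $0\le i\le n-4$. Thus
\[
d\asymp m^{5\cdot2^{n-4}-1},\qquad\prod d/w_i\asymp m^{5\cdot2^{n-3}-n-1}.
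\]
For $n=3$ both maxima in the theorem are given by Series I. The lower bounds follow.

\subsection*{Upper bounds}
We prove these for all $0<\eps\le1$, by induction on $n$. Fano varieties of dimension at most two are rational, so we put $a_n=b_n=0$ for $n\le2$. Then $2a_{n-1}\le a_n$ and $2b_{n-1}\le b_n$ for all $n$. We may assume $\eps\le1/2$. Let $X$ be an $\eps$-lc Fano $n$-fold, and construct its tower.

Suppose that $k_0$ is purely transcendental over some $k_j$ with $1\le d_j\le2$. Then $X$ is birational to $X_j\times\PP^{d_j}$. By \eqref{mld} we have $\delta_1\gtrsim\eps^{r_0+1}$. If $r_0=r_1=1$, then $\lambda_1\lesssim1/\eps$ by Proposition \ref{dir}(1), and so $\delta_2\gtrsim\eps^4$. In every case $\delta_j\gtrsim\eps^{2^{d_j}}$. Taking a product with a projective space increases neither $\bdeg$ nor $\bpar$, so these $X$ are covered by induction.

For the remaining $X$, Proposition \ref{gain} applies. Since $1\le\tau_0\le2/\eps$, we may write $\lambda_0/\eps\asymp\eps^{-\theta}$ with $0\le\theta\le1$. Define a non-decreasing sequence by
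\[
T_1=\theta,\qquad T_2=1,\qquad T_3=2,\qquad T_i=2^{i-4}(4+\theta)\quad(i\ge4),
\]
and put $U_d=1+T_1+\dots+T_d$. Then $U_d=T_{d+1}$ for $d\ge3$. We claim that
\begin{equation}\label{final}
\lambda_l/\eps\lesssim\eps^{-T_{d_l+1}}\quad\text{for all }l.
\end{equation}

This holds for $l=0$, and for $1\le d_l\le2$ it is Proposition \ref{gain}. Assume it up to $l$, write $d=d_l$ and $r=r_l$, and suppose $d+r\ge3$. By \eqref{mld} we have $\delta_l\gtrsim\eps^{U_d}$. Hence $\alpha_l\gtrsim\eps^{rU_d}$ by Proposition \ref{dir}(1). Therefore $\lambda_{l+1}/\eps\lesssim\eps^{-e}$, where
\[
e=\begin{cases}
1+r&d=0,\ r\ge3,\\
1+r(1+\theta)&d=1,\ r\ge2,\\
2+r(2+\theta)&d=2,\ r\ge1,\\
(1+r)T_{d+1}&d\ge3,\ r\ge1.
\end{cases}
\]
In each line $e\le T_{d+r+1}$ for the least allowed $r$. Increasing $r$ by one at most doubles $e$, and it doubles $T_{d+r+1}$. This proves \eqref{final}.

Repeated use of Lemma \ref{width} gives a coordinate system $x_1,\dots,x_n$ of $\C(X)/\C$ in which $x_i$ has width $\lambda_l$ for $d_l<i\le d_{l+1}$. By \eqref{final},
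\[
\tau_0L_0\cdot C_i\lesssim\eps^{-(T_i-\theta)}.
\]
Let $|mL_0|$ be the birational system of Lemma \ref{mfs}, with $m\lesssim\tau_0$. A general ratio $y$ of two of its sections generates $\C(X)$ over $\C(x_1,\dots,x_n)$. The irreducible equation $P(x_1,\dots,x_n,y)=0$ is a birational model of $X$, and
\[
\deg_yP\lesssim1,\qquad\deg_{x_i}P=\deg_iy\le mL_0\cdot C_i\lesssim\eps^{-(T_i-\theta)}.
\]
So $P$ has total degree $\lesssim\eps^{-(T_n-\theta)}$, and the polynomials with these partial degrees form a space of dimension $\lesssim\eps^{-(U_n-1-n\theta)}$. Both exponents are affine functions of $\theta$. Evaluating at $\theta=0$ and $\theta=1$ gives
\[
T_n-\theta\le a_n,\qquad U_n-1-n\theta=2^{n-3}(4+\theta)-1-n\theta\le b_n.
\]
For fixed $\eps$ only finitely many multidegrees occur. The disjoint union of the corresponding linear systems on $(\PP^1)^{n+1}$ is a parameter scheme of finite type and of dimension $\lesssim\eps^{-b_n}$. This proves both upper bounds. \qed

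\end{document}
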